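# Round arcs in the nef cone of the square of a very general curve

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $C$ be a very general complex curve of genus $g$. On $C\times C$ put $f_1=[\mathrm{pt}\times C]$, $f_2=[C\times \mathrm{pt}]$ and $\delta=[\Delta]$. Fulger and Murayama [FM, Question 1.3] ask whether, for $a>1$ and large $g$, the square-zero class
$$N_a=af_1+\Big(1+\frac g{a-1}\Big)f_2-\delta$$
is nef. Put $\lambda=1/(a-1)$ and
$$D_\lambda=\lambda N_a=(1+\lambda)f_1+(\lambda+g\lambda^2)f_2-\lambda\delta .$$
Exchanging the factors replaces $\lambda$ by $1/(g\lambda)$, so only $\lambda\ge 1/\sqrt g$ matters.

**Previous results.**

* The class $N_a+(g-1)(a-1)f_2$ is nef (Vojta [V], Rabindranath [Ra]).
* The class $N_2$ is nef for $g\neq2$. This is the main theorem of [FM].
* The symmetric class $N_{1+\sqrt g}$ is nef when $g$ is a square (Kouvidakis [K]). For $g\ge10$ its nefness follows from Nagata's conjecture (Ciliberto–Kouvidakis [CK], Ross [Ro]).

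I recall, but cannot check, 2026 announcements (by OpenAI) of Nagata's conjecture and of the eventual maximality of multipoint Seshadri constants on a fixed polarized surface. I therefore treat the symmetric case as known. I know no result that gives, for any $g\ge2$, an interval of values of $a$, or even one value $a<2$.

Write $\|\lambda\|$ for the distance from $\lambda$ to $\mathbb Z$.

**Theorem.**

* **(A)** If $g=3$ or $g\ge5$, then $N_a$ is nef for every real $a$ with $1<a\le 3/2$, that is, for all $\lambda\ge2$.
* **(B)** If $g\ge75$, then $D_\lambda$ is nef for every real $\lambda>0$ with $\|\lambda\|\ge1/\sqrt g$. This includes all $a$ with $3\le a\le1+\sqrt g$.

**Corollary.**

1. For **every** real $a>1$, the class $N_a$ is nef for all sufficiently large $g$.
2. For $g=3$ and $g\geq5$, the boundary of the nef cone contains the cone over an arc of a conic.
3. For $g\ge75$ and all $1<a\le1+\sqrt g$, the class $N_a+\frac13f_2$ is nef.

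*Proof.* For (1), use (A) if $\lambda\ge2$, [FM] if $\lambda=1$, and otherwise (B) with $g\ge\max(75,\|\lambda\|^{-2})$. Part (2) follows from (A).

For (3), an uncovered $\lambda$ exceeds $3/4$ and lies in an interval $[\lambda_0,\lambda_1]$ of length $1/\sqrt g$ whose endpoints give nef classes. By convexity, $D_\lambda+g(\lambda-\lambda_0)(\lambda_1-\lambda)f_2$ is nef, and the added coefficient is at most $1/4$. ∎

So the question has a positive answer for each $a$. I do not obtain a genus bound independent of $a$: for fixed $g\geq75$, the windows $0<|\lambda-1|<1/\sqrt g$ and $0<2-\lambda<1/\sqrt g$ are not covered.

The main new tool is the degeneration of §4. It extends the one in [Ro] and [FM] by smoothing nodes at rates tuned to $\lambda$. Part (A) uses only §§2–4. No announced result is assumed.

## 2. Tools

If a class is nef on one member of an irreducible family, it is nef on the very general member [L, 1.4.14]. Since the nef cone is closed, it suffices to treat a dense set of rational $\lambda$.

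For rational $s\ge0$, put $[s](u,v)=\min(u,sv)$ on $\mathbb R_{\ge0}^2$. A *type* is a sum $\nu=\sum m_j[s_j]$ with rational $m_j\ge0$. Its *mean* is $\sum m_js_j$.

Given local coordinates $(z,w)$ at a point of a smooth surface, $\nu$ defines an exceptional $\mathbb Q$-divisor $E_\nu$ on a toric blow-up. Its coefficient on the curve with primitive vector $(u,v)$ is $\nu(u,v)$. It is the divisor of the formal ideal $\prod(z,w^{s_j})^{m_j}$, and
$$|\nu|:=-E_\nu^2=\sum_{j,k}m_jm_k\min(s_j,s_k).$$
A function *has type $\ge\nu$* if each of its monomials $z^iw^j$ satisfies $iu+jv\ge\nu(u,v)$ for all $u,v\geq 0$. Type $\geq m[1]$ means multiplicity $\geq m$.

**Lemma 1.** Let $D=L-\sum E_{\nu_l}$, where $L^2=\sum|\nu_l|>0$ and $L$ has positive degree on some nef class. Then $D$ fails to be nef if and only if there are integers $M>N>0$ and a nonzero section of $NL$ with types $\ge M\nu_l$.

We call such a section an *excess section*.

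*Proof.* An excess section gives an effective class of $D$-degree $(N-M)L^2<0$.

Conversely, $D$ lies in the closed positive cone, so it has a Zariski decomposition $D_++D_-$. If $D_-\ne0$, then $D_+^2=-D_-^2>0$. So $D$ is big, and so is $L-(1+\varepsilon)\sum E_{\nu_l}$ for small $\varepsilon>0$. ∎

On $\mathbb P^1\times\mathbb P^1$ and on $(\mathbb C^*)^2$, types refer to local coordinates on the two factors unless stated otherwise. A rational convex polygon $P$ defines a toric $\mathbb Q$-divisor $L_P$. A configuration of typed points in $(\mathbb C^*)^2$ *fills* $P$ if $\sum|\nu_l|=2\operatorname{area}P$ and $L_P-\sum E_{\nu_l}$ is nef.

The next lemma is a form of Dumnicki's diagram-cutting method.

**Lemma 2.** Let $\ell(i,j)=\ell_1i+\ell_2j$ be an integral linear form, and put $\tau_t(z,w)=(t^{\ell_1}z,t^{\ell_2}w)$. Cut $P$ into $P_-=P\cap\{\ell\le c\}$ and $P_+=P\cap\{\ell\ge c\}$. If $\Xi_\pm$ fills $P_\pm$, then $\tau_t\Xi_-\cup\tau_t^{-1}\Xi_+$ fills $P$ for very general $t$.

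*Proof.* Otherwise one pair $(M,N)$ gives excess sections for infinitely many $t$. It then gives one over $\mathbb C(t)$, say $\Phi=\sum_{m\in NP}c_m(t)z^{m_1}w^{m_2}$.

Let $\Phi_-$ and $\Phi_+$ be the leading coefficients at $t=0$ of $\Phi\circ\tau_t$ and $\Phi\circ\tau_t^{-1}$. They have types $\geq M\nu_l$ at $\Xi_-$ and $\Xi_+$ respectively. An exponent $m_\mp$ of $\Phi_\mp$ minimizes $\operatorname{ord}c_m\pm\ell(m)$, so $\ell(m_-)\le\ell(m_+)$. Hence $\Phi_-$ is supported in $NP_-$ or $\Phi_+$ is supported in $NP_+$. This contradicts Lemma 1. ∎

The third lemma is the usual criterion for parabolic semistability.

**Lemma 3.** Let $S\to\mathbb P^1$ be a $\mathbb P^1$-bundle. At points over distinct $q_i$, choose coordinates $(z_i,w_i)$ with $w_i$ pulled back from the base. Let $L$ have fibre degree $1$ and $L^2=\sum s_i$. Then $D=L-\sum E_{[s_i]}$ is nef provided every section $\Sigma$ satisfies
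$$\Sigma^2+\sum\big(s_i-2\min(s_i,n_i)\big)\ge0, \tag{1}$$
where $n_i$ is the contact order of $\Sigma$ with $z_i=0$ over $q_i$. For finite $n_i$, the left side equals $\Sigma^2-\sum n_i+\sum|s_i-n_i|$.

*Proof.* Since $(L-\Sigma)^2=0$, the left side of (1) is twice the degree of $D$ on the strict transform of $\Sigma$.

Take a cyclic cover of the base of degree $d$, totally ramified over the $q_i$, with all $ds_i\in\mathbb Z$. After pulling back, blow up the ideals $(z_i,w_i^{s_i})$ and contract the old fibres. This gives a $\mathbb P^1$-bundle with a Galois action. The pullback of $D$ has degree $0$ on the contracted curves, so it descends to a class $D'$ of fibre degree $1$ and square $0$.

Such a class is nef unless there is a section $\Sigma'$ of negative square [L, §1.5.A]. In that case $\Sigma'$ is unique and $D'\cdot\Sigma'<0$. Being Galois invariant, it descends to a section violating (1). ∎

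## 3. Two families of nef classes on blow-ups of $\mathbb P^1\times\mathbb P^1$

Let $H=[z=\text{const}]$ and $F=[w=\text{const}]$. For a configuration of typed points put
$$Q=H+yF-\sum E_{\nu_l},\qquad y=\tfrac12\sum|\nu_l| .$$
Then $Q^2=0$. If $Q$ is nef, then $y$ is at least the mean of each $\nu_l$: intersect with the line $z=\text{const}$ through that point.

**Proposition 4.** Let $\nu=(1-\theta)[s_0]+\theta[s_1]$ have mean $\lambda$, with $0<s_0<s_1$ and $0<\theta<1$. For two points of type $[\lambda]$ and $2k\geq2$ points of type $\nu$, in very general position, $Q$ is nef.

*Proof.* Put $\mu=\theta(1-\theta)(s_1-s_0)$, so that $|\nu|=\lambda-\mu$. We first show that the point $(1,1)$ with type $\nu$ fills the triangle
$$T=\{0\le i\le1,\ \ \mu(1-i)\le j\le\lambda(1-i)\}.$$

The Newton boundary of $\nu$ has vertices $(0,\lambda)$, $(\theta,(1-\theta)s_0)$ and $(1,0)$. It is the graph of $\omega(i)=\lambda(1-i)-\chi(i)$, where $\chi$ is the tent function with $\chi(0)=\chi(1)=0$ and peak $\chi(\theta)=\mu$.

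Suppose $\Phi$ is an excess section supported in $NT$, and write $\Phi=\sum_{n=0}^N(z-1)^n\Phi_n(w)$. Each nonzero $\Phi_n$ has degree at most $\lambda(N-n)$. It vanishes at $w=1$ to order at least $M\omega(n/M)>N\omega(n/N)$. Therefore
$$\operatorname{ord}_{w=0}\Phi_n<N\chi(n/N).$$

Let $w^eR(z)$ be the lowest term of $\Phi$ in $w$. Then $R$ involves only powers $(z-1)^n$ with $N\chi(n/N)>e$. These $n$ lie in an open interval of length $N-e/\mu$, so $\operatorname{ord}_{z=0}R<N-e/\mu$. But support in $NT$ forces $\operatorname{ord}_{z=0}R\ge N-e/\mu$. This contradiction proves the claim. Inverting $z$ and $w$ proves it for $-T$.

Now put the two points of type $[\lambda]$ at $(0,0)$ and $(\infty,\infty)$. We must fill the parallelogram
$$0\le i\le1,\qquad 0\le j-\lambda(1-i)\le k(\lambda-\mu).$$
Cut it into $k$ equal parallelograms, and cut each of these into translates of $T$ and $-T$. Lemma 2 finishes the proof. ∎

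**Proposition 5.** Let $\lambda\ge2$ and let $q_1,\dots,q_4\in\mathbb P^1$ be very general. For type $[\lambda]$ at $(q_2,q_1)$, $(q_1,q_2)$, $(q_4,q_3)$ and $(q_3,q_4)$, the class $Q$ is nef.

*Proof.* We check (1) for the graph $z=R(w)$ of a map of degree $d$. Its square is $2d$. If $d=0$, at most one $n_i$ is nonzero, and (1) holds.

If $d\ge1$, Riemann–Hurwitz gives $\sum n_i-2d\le2$, and we need $\sum|\lambda-n_i|\ge\sum n_i-2d$. Order the $n_i$ increasingly. If they are not all equal, then
$$\sum|\lambda-n_i|\ge n_3+n_4-n_1-n_2.$$
The right side is a positive integer with the parity of $\sum n_i$, which suffices.

The only remaining case is $n_i=n$ for all $i$, with $d=2n-1$. If $n=1$, then $4(\lambda-1)\ge2$ suffices. If $n\ge2$, the critical points of $R$ are exactly the $q_i$, and they are periodic. By Thurston's rigidity theorem [DH], rational maps of degree $\geq2$ with all critical points periodic form countably many conjugacy classes. A very general cross-ratio excludes this case. ∎

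## 4. The degeneration, and proof of (A)

### 4.1 Toroidal models

Let $G$ be a metric graph of genus $g$ with rational lengths. For each vertex $v$, take $C_v=\mathbb P^1$ with distinct marked points indexed by the half-edges at $v$. Gluing gives a nodal curve, which is stable in our cases. It has a smoothing $\mathcal C$ over some $\mathbb C[[t^{1/d}]]$ in which an edge of length $\ell$ gives a node $zz'=t^\ell$. For a rational point $v$ inside an edge, let $C_v$ be $\mathbb P^1$ marked at $0,\infty$.

For a piecewise affine function on $G$, let $\operatorname{div}$ record the sum of the outgoing slopes at each point. *Harmonic* means $\operatorname{div}=0$.

The fibre square of $\mathcal C$ is toroidal, with polyhedral complex $G\times G$. We use the standard dictionary of [KKMS]. After base change, a fine enough rational subdivision gives a proper flat model with reduced special fibre. Its components $X_\xi$ correspond to the vertices $\xi=(u,v)$ of the subdivision. Up to toric modifications of the boundary, which affect neither nefness nor squares, $X_\xi=C_u\times C_v$. The quadrants at $\xi$ correspond to pairs of marked points.

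A continuous function $\phi$ that is rational affine on each cell defines a vertical $\mathbb Q$-Cartier divisor $V_\phi$. Its restriction to $X_\xi$ is the class of the boundary divisor whose coefficients are the slopes of $\phi$ in the primitive directions at $\xi$. In particular:

* **(a)** A function of $u$ alone contributes $(\operatorname{div}\phi)(u)\,H$. A function of $v$ alone contributes $(\operatorname{div}\phi)(v)\,F$.
* **(b)** A germ equal to $-\nu$ on one quadrant and to $0$ on the others contributes $-E_\nu$.
* **(c)** Let $\eta$ be a sum of harmonic germs in $u$ and in $v$. A multiple of its divisor is the divisor of a rational function, so $\eta$ contributes $0$. The germ $\max(0,-\eta)$ contributes a positive multiple of the polar divisor. This is disjoint from the zero divisor, so it is nef of square zero.

We always include the diagonal of $G\times G$ in the subdivision. The closure $\overline\Delta$ is then Cartier, with equation $1-z/w$ or $1-w/z$ over a pair of equal nodes. It meets only the components $X_{(v,v)}$. There it cuts out the strict transform of the diagonal, of class $H+F-\sum E_{[1]}$, summed over the diagonal pairs of marked points.

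### 4.2 Three graphs

**I.** Let $g\ge3$ be odd and let $\lambda>2$ be rational and not an integer. Put
$$c_0=c_1=1-\frac{\lfloor\lambda-1\rfloor}{\lambda-1}\in(0,\tfrac12),\qquad c_2=\dots=c_g=\frac{1-2c_0}{g-1}.$$
Join two vertices $A,B$ by *arcs* $e_0,\dots,e_g$. The arc $e_i$ has length $\ell=1/c_i$, and we assign it the *period* $\Lambda=1/c_i+1/(1-c_i)$. Thus $\ell/\Lambda=1-c_i$.

**II.** Let $g\ge6$ be even. Take graphs of kind I of genera $3$ and $g-3$, called the *blocks*. On each, mark the point of $e_0$ at distance $\ell/(1+\lambda)$ from $A$. Identify these two points to a vertex $O$. We still regard each $e_0$ as a single arc.

**III.** Let $\lambda>0$ be rational. Take one vertex $A=B$ and $g$ loops, each an arc with $\ell=\Lambda=1$.

Define an involution $*$ on vertices and half-edges. It exchanges $A$ with $B$, and exchanges the two ends of each arc. It fixes $O$, and exchanges the two half-edges at $O$ that lie on the same arc.

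For each arc $e$, write $(\lambda-1)\ell/\Lambda=n+\theta$ with $n\in\mathbb Z$ and $0\le\theta<1$. Set
$$s_j=1+(n+j)\Lambda/\ell\quad(j=0,1),\qquad m_0=1-\theta,\quad m_1=\theta,\qquad \nu_e=m_0[s_0]+m_1[s_1].$$
The type $\nu_e$ has mean $\lambda$. In cases I and II, the lengths were chosen so that $\nu_{e_0}=\nu_{e_1}=[\lambda]$.

For a vertex $v$, let $Q_v$ be the class $Q$ on $C_{v^*}\times C_v$ for the following configuration: each half-edge $\epsilon$ at $v$, lying on an arc $e$, gives the point $(\epsilon^*,\epsilon)$ with type $\nu_e$.

**Proposition 6.** If the marked points can be chosen so that every $Q_v$ is nef, then $D_\lambda$ is nef for a very general curve of genus $g$.

*Proof.* **Step 1: a function on $G\times G$.** Parametrize an arc $e$ by $[0,\ell]$, from $A$ to $B$. Define $h:G\to\mathbb R/\Lambda\mathbb Z$ as follows.

* On $e$, it is the parameter.
* In cases I and II, it increases linearly from $\ell$ to $\Lambda$ along each other arc from $B$ to $A$.
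* It is constant on the other block (case II) or on the other loops (case III).

The map $h$ is harmonic. In cases I and II this is because $\sum_{j\ne i}c_j/(1-c_i)=1$.

Let $\sigma:\mathbb R\to\mathbb R$ be continuous, with $\sigma(0)=0$ and slope $k$ on $[k\Lambda,(k+1)\Lambda]$. Then $\sigma(x+\Lambda)=\sigma(x)+x$, and $\sigma(x)=\max(0,-x)$ for $|x|\le\Lambda$. For $u\in G$ and $v\in[0,\ell]$, put
$$\Psi_e(u,v)=\lambda\,\sigma\big(h(u)-v\big)+\sum_{j=0,1}m_j\,\sigma\big(h(u)-\ell+s_jv\big).$$

Replacing the lift $h$ by $h+\Lambda$ adds $(1+\lambda)h-\ell$, which is harmonic and independent of $v$. So $\Psi_e(u,v)-\Psi_e(u,0)$ and $\operatorname{div}\Psi_e(\cdot,v)$ are well defined. At each vertex $v$ on $e$,
$$\operatorname{div}\Psi_e(\cdot,v)=\lambda\cdot(v)+(v^*). \tag{2}$$
At $B$ this uses $\ell-s_j\ell\in\Lambda\mathbb Z$. At $O$ it uses $\ell-\lambda v=v$.

We construct a continuous $\phi$ on $G\times G$ such that, over each arc $e$,
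$$\phi=\Psi_e+(\text{function of }u)+(\text{affine function of }v),\qquad \mathfrak a+\operatorname{div}\phi(\cdot,v)=\operatorname{div}\Psi_e(\cdot,v). \tag{3}$$
Here $\mathfrak a=\lambda(A)+(B)$, taken on the first block in case II.

In cases I and III, set $\phi=\Psi_e(u,v)-\Psi_e(u,0)+b_ev$. By (2), the resulting functions at $v=\ell$ differ by constants, and in case III they are constant. So suitable rational $b_e$ make them glue.

In case II, this construction gives $\phi_1,\phi_2$ over the two blocks. Replace $\phi_2$ by $\phi_2(u,v)-\phi_2(u,O)+\phi_1(u,O)$. Then (3) follows from (2) at $O$.

**Step 2: a divisor on the model.** Choose a subdivision adapted to $\phi$ and to all terms of the $\Psi_e$. Put
$$\mathcal D=\mathrm{pr}_1^*\mathcal A+\mathrm{pr}_2^*\mathcal B-\lambda\overline\Delta+V_\phi .$$
Here $\mathcal A$ and $\mathcal B$ are rational combinations of sections of $\mathcal C$ through smooth points. The multidegree of $\mathcal A$ is $\mathfrak a$, and that of $\mathcal B$ is chosen in Step 4. We show that $\mathcal D$ is nef of square zero on each $X_{(u_0,v_0)}$.

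**Step 3: $v_0$ is not a vertex of $G$.** By (3) and (a), the function of $u$ cancels $\mathcal A$. The first term of $\Psi_e$ has a corner only if $u_0=v_0$. There it contributes $\lambda$ times the polar divisor of $z/w$, which cancels $-\lambda\overline\Delta$.

The arguments of the other two terms differ by $\Lambda v_0/\ell\notin\Lambda\mathbb Z$. So at most one of them has a corner at $(u_0,v_0)$. By (c), the restriction of $\mathcal D$ is nef of square zero.

**Step 4: $v_0$ is a vertex of $G$.** Let $\epsilon$ be a half-edge at $v_0$, on the arc $e$. Now let $v$ denote a small distance along $\epsilon$. Put $\kappa=1$ if $v_0^*\ne v_0$, and $\kappa=2$ otherwise. We claim that
$$\phi=\phi(u,v_0)+b_\epsilon v+\psi_\epsilon(u,v),$$
where $b_\epsilon$ is a constant and $\psi_\epsilon$ has the following form.

* Near $u=v_0$ and $u=v_0^*$, it equals $-\lambda[1]$ on the quadrant $(\epsilon,\epsilon)$, equals $-\nu_e$ on $(\epsilon^*,\epsilon)$, and vanishes on the other quadrants.
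* Near any other point of $G$, it equals $0$ or $-\lambda v$. The latter occurs for exactly $\kappa$ half-edges $\epsilon$.

At the initial end of an arc, direct substitution gives
$$\Psi_e(u,v)-\Psi_e(u,0)=\begin{cases}\lambda\max(0,v-h)-\nu_e(\ell-h,v),&0\le h\le\ell,\\ 0,&\ell\le h\le\Lambda.\end{cases}$$
This has the stated form. The terminal end is the same, because $(h,v)\mapsto(\ell-h,\ell-v)$ changes $\Psi_e$ by an affine function of $(h,v)$.

At $O$, let $\eta=\pm(h-h(O))\in[-\Lambda/2,\Lambda/2]$, with the sign that makes it increase along $\epsilon$. The increment of $\Psi_e$ is $\lambda v-\lambda\min(\eta,v)$ for $\eta\ge0$, and $\lambda v-\min(-\eta,\lambda v)$ for $\eta\le0$. Absorbing $\lambda v$ into $b_\epsilon v$ proves the claim.

By (2) and (3), $\mathcal A$ and $\phi(u,v_0)$ together contribute $H$ times the coefficient of $u_0$ in $\lambda(v_0)+(v_0^*)$. The divisor $\mathcal B$ and the terms $b_\epsilon v$ contribute $\beta F$. The number $\beta$ is independent of $u_0$, and we can prescribe it by choosing $\mathcal B$.

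Adding the contributions of the $\psi_\epsilon$ and of $-\lambda\overline\Delta$ gives
$$\mathcal D|_{X_{(u_0,v_0)}}\equiv\begin{cases}H+(\beta-(\kappa-1)\lambda)F-\sum_\epsilon E_{\nu_e},&u_0=v_0^*,\\ (\beta-\kappa\lambda)F,&u_0\ne v_0^*.\end{cases}$$
Choose $\beta$ so that the first class is $Q_{v_0}=H+yF-\sum E_{\nu_e}$. The second is then $(y-\lambda)F$. It is nef, because nefness of $Q_{v_0}$ gives $y\ge\lambda$.

**Step 5: the generic fibre.** By specialization, $\mathcal D$ is nef on the geometric generic fibre. Its square there is the sum of its squares on the components, hence $0$. Its class is $(1+\lambda)f_1+bf_2-\lambda\delta$ for some $b$, with square $2(b-\lambda-g\lambda^2)$. So the class is $D_\lambda$. Irreducibility of $\mathcal M_g$ finishes the proof. ∎

**Proof of (A).** Use graph I for odd $g$ and graph II for even $g$. On each block, $e_0$ and $e_1$ have type $[\lambda]$. The remaining arcs are even in number and share one type of mean $\lambda$, with $s_0\geq1$.

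Between consecutive integers, $(\lambda-1)(1-c_2)$ is a nonconstant affine function of $\lambda$. So this shared type has $0<\theta<1$ for a dense set of rational $\lambda>2$.

For very general marked points, $Q_A$ and $Q_B$ are nef by Proposition 4, and $Q_O$ is nef by Proposition 5. Apply Proposition 6. ∎

## 5. Proof of (B)

### 5.1 Interpolation with weighted degree

For $\alpha=\beta$, the next statement is Nagata's inequality, which I do not claim as new. The idea of combining the normal bundle of an elliptic curve with degenerating theta functions comes from my recollection of the announcement mentioned in §1. Here is a full proof of the weighted form that we need.

**Proposition 7.** Let $\alpha\ge2$ and $\beta\ge3$, with $r=\alpha\beta\in\mathbb Z$. Give $z,w$ the weights $1/\alpha,1/\beta$. If a nonzero polynomial of weighted degree $\le N$ has multiplicity $\ge m$ at $r$ very general points of $\mathbb C^2$, then $m\le N$.

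*Proof.* By taking powers, it suffices to prove $m\le N+1$. Fix an integer $m>N+1$. We need one configuration at which evaluation of jets of order $<m$ is injective.

Put $c=\min(\alpha/2,\beta/3)\ge1$ and $b=r/c=\max(3\alpha,2\beta)$. Since $c<b$, we can write $r=kc+\kappa b$ with $k\in\mathbb Z$ and $0<\kappa<1$. Let $T$ be the triangle with vertices $(-\kappa b,0)$, $((1-\kappa)b,0)$ and $(0,c)$. Choose distinct $\zeta_1,\dots,\zeta_r$ on the unit circle.

*Step 1. No nonzero Laurent polynomial $\Phi(\zeta,\eta)$ supported in $(N+1)T$ has multiplicity $\ge m$ at all the points $(\zeta_l,\zeta_l^k)$.*

Substitute $\eta=\zeta^k\eta'$. Then $T$ becomes a translate of the triangle with vertices $(0,0),(b,0),(r,c)$. Since $b\le r$, its horizontal width is $r$ and its longest vertical chord has length $bc/r=1$.

Write $\Phi=(\eta'-1)^e\Phi_1$ with $\Phi_1(\zeta,1)\ne0$. Over every exponent of $\zeta$ that occurs, the vertical chord of the dilated triangle has length at least $e$. So $e\leq N+1$, and these exponents lie in an interval of length $r(N+1-e)$. But $\Phi_1(\zeta,1)$ has at least $r(m-e)$ zeros in $\mathbb C^*$, counted with multiplicity. This contradicts $m>N+1$.

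*Step 2. Passage to an elliptic curve.*

For integers $0\le j\le cN$, put $n_j=\lfloor b(N-j/c)\rfloor+1\le b(N+1-j/c)$. Choose an irrational $\kappa'\in(0,1)$ so close to $\kappa$ that every integer $i$ with $0<i+\kappa'n_j<n_j$ satisfies $(i,j)\in(N+1)T$.

For $0<q<1$ and the $n$ integers $i$ with $0<i+\kappa'n<n$, put
$$\vartheta_{n,i}(\zeta)=\sum_{p\in\mathbb Z}q^{\,p(i+\kappa'n)+np(p-1)/2}\,\zeta^{i+pn}.$$
These functions satisfy $\vartheta_{n,i}(q\zeta)=(q^{\kappa'}\zeta)^{-n}\vartheta_{n,i}(\zeta)$. For fixed $n$ they are independent, since the $i$ are distinct modulo $n$. Thus $\vartheta_{1,0}$ has a single zero $o$ on $Z=\mathbb C^*/q^{\mathbb Z}$, and the quotients $\vartheta_{n,i}/\vartheta_{1,0}^n$ form a basis of $H^0(Z,no)$.

The exponent of $q$ is positive for every $p\ne0$. So these quotients tend to $\zeta^i$, locally uniformly, as $q\to0$. By Step 1, for small $q$ the jet evaluation at the points $(\zeta_l,\zeta_l^k)$ is injective on
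$$\bigoplus_jH^0(Z,n_jo)\,\eta^j .$$
Fix such a $q$.

*Step 3. Passage to the plane.*

Embed $Z\setminus\{o\}$ as a Weierstrass cubic $f=z^2-w^3-a_4w-a_6=0$. The weighted degree of $f$ is $1/c$. Divide repeatedly by $f$, as a polynomial in $z$ if $2/\alpha\ge3/\beta$ and in $w$ otherwise. This writes the space of polynomials of weighted degree $\le N$ as $\bigoplus U_jf^j$, where $U_j$ consists of the remainders of weighted degree $\le N-j/c$.

The functions $z,w$ have poles of orders $3,2$ at $o$. So restriction embeds $U_j$ in $H^0(Z,n_jo)$.

Near each point $\zeta_l\in Z$, extend $\zeta$ to local coordinates $(\zeta,f)$ on $\mathbb C^2$, and put $f=t\eta$. For $\Phi_j\in U_j$,
$$\sum t^{-j}\Phi_jf^j=\sum\Phi_j(\zeta,t\eta)\,\eta^j\ \longrightarrow\ \sum\Phi_j|_Z\,\eta^j\qquad(t\to0).$$
By Step 2, for small $t\ne0$ jet evaluation is injective at the $r$ points $(\zeta,f)=(\zeta_l,t\zeta_l^k)$. ∎

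### 5.2 Hirzebruch surfaces

**Proposition 8.** Let $g\ge75$ and $e\in\{0,1\}$. Let $\theta\in(0,1)$ be rational with $\|\theta\|\ge1/\sqrt g$. Let $L$ on $\mathbb F_e$ have fibre degree $1$ and $L^2=g\theta^2$. Then $L-\theta\sum_{l=1}^gE_l$ is nef on the blow-up at $g$ very general points.

*Proof.* Elementary transformations at $g$ general points turn $\mathbb F_e$ into $\mathbb F_{e'}$, where $e'\in\{0,1\}$ and $e'\equiv e+g \pmod 2$. They replace $\theta$ by $1-\theta$. So we may assume $x=1/\theta\in[2,\sqrt g]$.

*A partition of $g$.* Call an integer $r$ *admissible* if $r\ge3x$, or if $x\ge3$ and $r\ge2x$. Then Proposition 7 applies to $(\alpha,\beta)=(x,r/x)$, after exchanging the variables if necessary. We claim that $g=\sum r_i$ with all $r_i$ admissible and
$$\sum\|r_i/x^2\|\ge1. \tag{4}$$

If $x\ge7$, put $R=\lfloor x^2/2\rfloor$. Split $g$ into $\max(3,\lceil g/R\rceil)$ parts differing by at most $1$. Their average is at least $\min(x^2/3,3R/4)=x^2/3$. So each part lies between $x^2/3-1\ge2x$ and $x^2/2$. The sum in (4) is then $g/x^2\ge1$.

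If $x\le7$, the following table gives an admissible $r\le15$ with $\|r/x^2\|\ge1/4$. Use the parts $r,r,r,r,g-4r$.

| $x^2$ | $[4,5]$ | $[5,6.4]$ | $[6.4,8.8]$ | $[8.8,12]$ | $[12,20]$ | $[20,49]$ |
|---|---|---|---|---|---|---|
| $r$ | 7 | 8 | 11 | 15 | 9 | 14 |

*A nef class with weighted points.* Put $s_i=r_i\theta^2$. On an affine chart take coordinates $w_i=w-q_i$ and $z_i=z-\varphi_i(w)$, with distinct $q_i$ and general polynomials $\varphi_i$ of large degree.

In (1) we may replace $n_i$ by $\min(n_i,\lceil s_i\rceil)$. The sections of a given square $\Sigma^2$ form a family of dimension $\Sigma^2+1$. So generality gives $\sum n_i\le\Sigma^2+1$ for these truncated contact orders. Then (4) implies (1), and $L-\sum E_{[s_i]}$ is nef.

*Colliding the points.* This step is a weighted version of Biran's gluing argument. If the proposition fails, then by Lemma 1 and countability one pair $M>N$ gives excess sections for all configurations.

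For each $i$, take $r_i$ points
$$(z_i,w_i)=(t^dz_{il},\,t^{d/s_i}w_{il}),$$
where the $(z_{il},w_{il})$ are very general and $d$ is sufficiently divisible. There is an excess section $\Phi_t$, polynomial in $t$, with $\Phi_0\ne0$.

Let $\kappa_i$ be the minimum of $j+k/s_i$ over the monomials $z_i^jw_i^k$ of $\Phi_0$. Consider the leading coefficient at $t=0$ of $\Phi_t(t^dz_i,t^{d/s_i}w_i)$. It involves only monomials with $j+k/s_i\le\kappa_i$. So its weighted degree for $(\alpha,\beta)=(x,r_i/x)$ is at most $\theta\kappa_i$. It also has multiplicity $\ge M\theta$ at the points $(z_{il},w_{il})$.

Proposition 7 gives $\kappa_i\ge M$ for all $i$. Thus $\Phi_0$ is an excess section for the nef class $L-\sum E_{[s_i]}$, a contradiction. ∎

### 5.3 Conclusion

By (A), we may assume that $\lambda=n+\theta$ is rational, with $n\in\{0,1\}$ and $\theta$ as in Proposition 8. Use graph III. All arcs have type
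$$\nu=(1-\theta)[n]+\theta[n+1].$$
Put $y=g|\nu|=g(n+\theta^2)\ge1$.

**Claim.** For $g+1$ very general points of $\mathbb P^1\times\mathbb P^1$, the point numbered $0$ of type $[1]$ and the others of type $\nu$, the class $Q$ is nef.

*Proof.* If $n=0$, make an elementary transformation at point $0$ and apply Proposition 8.

If $n=1$, make elementary transformations at all $g+1$ points. Then $Q$ becomes the class of Proposition 8, at the points $P_1,\dots,P_g$ given by the tangent directions $z=\text{const}$. We must show that these points can be very general.

Split $\{0,\dots,g\}=I\sqcup J$ with $0\in I$ and $e=|I|-|J|\in\{0,1\}$. Consider the maps $\mathbb F_e\dashrightarrow\mathbb P^1\times\mathbb P^1$ given in a fibre coordinate $\zeta$ by
$$z=\frac{a_{11}(w)\zeta+a_{12}(w)}{a_{21}(w)\zeta+a_{22}(w)},\qquad \deg a_{k1}\le|I|,\quad\deg a_{k2}\le|J|.$$
When the determinant has $g+1$ simple zeros $q_i$, this map inverts such an elementary transformation. The point $P_i$ is the point over $q_i$ where the $w$-derivative of $z$ (or of $1/z$) vanishes.

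We show that $(a_{kl})\mapsto(P_1,\dots,P_g)$ is a submersion at
$$a_{11}=\prod_{i\in I}(w-q_i),\qquad a_{22}=\prod_{j\in J}(w-q_j),\qquad a_{12}=a_{21}=0,$$
for general $q_i$. Varying the diagonal entries moves the $q_i$ freely. Varying $a_{12}$ fixes the $P_j$ with $j\in J$, and moves $P_i$, for $i\in I\setminus\{0\}$, to
$$\zeta=-\frac{(a_{12}/a_{22})'(q_i)}{(a_{11}/a_{22})'(q_i)} .$$
The quotient $a_{12}/a_{22}$ can be any sum $\sum_Jb_j/(w-q_j)$. The matrix $\big((q_i-q_j)^{-2}\big)_{i\in I\setminus\{0\},\,j\in J}$ has full row rank, as one sees by letting each $q_i$ approach a different $q_j$. So these $P_i$ move freely in their fibres. The same argument with $a_{21}$ handles $J$, since $|J|\le|I|$.

The image therefore contains a Euclidean open set, and hence a very general configuration. Proposition 8 proves the Claim. ∎

Cut the rectangle $[0,1]\times[0,y]$ along the line $i-j=(1-y)/2$. One half is
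$$\{0\le i\le1,\ \ 0\le j\le i+(y-1)/2\}.$$
With point $0$ placed at $(0,\infty)$, the Claim says that $g$ very general points of type $\nu$ fill this half. By central symmetry, the same holds for the other half.

Choose a very general $\Xi_-=\{(p_l,q_l)\}$ and put $\Xi_+=\{(q_l,p_l)\}$. Each fills its half. Apply Lemma 2 with $\tau_t(z,w)=(tz,w/t)$. For very general $t$, the rectangle is filled by the $2g$ points
$$(tp_l,\ q_l/t),\qquad(q_l/t,\ tp_l).$$
This says exactly that $Q_A$ is nef for graph III, when the ends of the $l$-th loop are marked by $tp_l$ and $q_l/t$. Proposition 6 proves (B). ∎
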